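\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\spn}{\operatorname{span}}

\title{Integer Programming over a Polyhedron with Two Quadratic
Constraints: Decidability and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two quadratic functions $f,h$ with integer coefficients and a
rational polyhedron $P$, we ask whether $P$ contains an integer point
with $h(x)=0$ and $f(x)\le0$. Integer programming is known to be
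decidable with one quadratic constraint and undecidable with many. We
prove that this two-constraint problem is decidable, with no restriction
on the number of variables, the number of linear inequalities, convexity
or boundedness. The proof follows the real solutions to infinity along an
isotropic direction of $h$, as in the proof of the S-lemma with equality.
No Lagrange multiplier need exist on $P$, but one exists at that
direction unless there is an integer solution, and the argument then
divides according to whether the multiplier is rational. As applications,
we decide integer programs with two quadratic inequalities and any number
of linear ones, and the decision version of the two-sided integer
generalized trust region subproblem over a polyhedron.
\end{abstract}

\section{Introduction}

Consider the functions $f(x)=x^TAx+2a^Tx+c$ and $h(x)=x^TBx+2b^Tx+d$ and
the polyhedron
\[
P=\{x\in\R^n:\ r_i^Tx\ge\beta_i,\ i=1,\ldots,m\},
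\]
where all data are integers, $A$ and $B$ are symmetric, and $r_i\ne0$. In
1973, Jeroslow \cite{Jer} proved that no algorithm solves integer
programs with quadratic constraints. His result uses many constraints,
which raises the question of how many can be allowed. Algorithms are
known for the two systems with a single one:
\begin{itemize}
\item[] (I$_1$)\quad $x\in P\cap\Z^n,\quad f(x)\le0$;
\item[] (I$_2$)\quad $x\in P\cap\Z^n,\quad h(x)=0$.
\end{itemize}
Del Pia, Dey and Molinaro \cite{DDM} showed that (I$_1$) is in NP, even
when some variables are continuous. For $P=\R^n$, system (I$_2$) was
decided by Siegel \cite{Sie}; see also \cite{GS81}. Grunewald and Segal
\cite{GS04} decided it for general $P$ in 2004.

Beyond one constraint, algorithms have needed extra hypotheses such as
boundedness or convexity \cite{KP}. It is recorded in \cite{DDM} that
mixed-integer feasibility with $3424$ quadratic inequalities is
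undecidable. It is also observed there that the small-solution method
stops at two inequalities, because the least solution of a Pell equation
can have exponentially many digits \cite{Lag}. See \cite{Kop,PKGH} for
accounts of these results. To our knowledge, it has remained open whether
integer programming with two quadratic constraints is decidable.

This paper treats the systems
\begin{itemize}
\item[] (I$_3$)\quad $x\in P\cap\Z^n,\quad h(x)=0,\quad f(x)\le0$;
\item[] (I$_4$)\quad $x\in P\cap\Z^n,\quad h(x)\le0,\quad f(x)\le0$.
\end{itemize}
A slack variable turns (I$_4$) into (I$_3$), so all four systems are
covered by our main result.

\begin{thm}\label{main}
There is an algorithm which, given $n$, $f$, $h$ and $P$, decides whether
{\rm(I$_3$)} has a solution.
\end{thm}

Over the reals and for $P=\R^n$, the corresponding theory is the S-lemma
with equality of Xia, Wang and Sheu \cite{XWS}, which extends Finsler's
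theorem \cite{Fin} and has recently been completed for the system $h=0$,
$f\le0$ in \cite{WSN}. We borrow the main idea of \cite{XWS}. They take a
direction $v$ with $v^TBv=0$, distinguish cases by whether $Bv$ and
$b^Tv$ vanish, and return an arbitrary point $y$ to the quadric as
$y+\alpha(y)v$. In this way they either drive $f$ to $-\infty$ or obtain
a multiplier $\mu$ making $f+\mu h$ convex. Two examples show why this is
not enough for (I$_3$).

\begin{exam}
Let $f=x_1x_2$, $h=x_3^2-2x_4^2-1$ and $P=\{x_1\ge0,\ x_2\ge0\}$. Then
$f\ge0$ on $P$, but $f+\mu h$ is convex for no $\mu$. Linear inequalities
thus destroy the multiplier.
\end{exam}

\begin{exam}\label{ex2}
Let $q_1=x_1^2+2y_1^2-4x_2y_2$ and $q_2=2x_1y_1-x_2^2-2y_2^2$, and
consider the system $q_2=1$, $q_1\le M$ with $M\ge2$. Here
\[
q_1-\sqrt2\,q_2=(x_1-\sqrt2y_1)^2+\sqrt2\,(x_2-\sqrt2y_2)^2,
\]
so the multiplier is irrational. The real solutions go to infinity in
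directions whose coordinates are linearly independent over $\Q$. No
rational linear form is bounded on them, so we cannot branch on one.
\end{exam}

Our approach is to show that every infeasible instance has a finite
certificate. If it had none, there would be a sequence of real solutions
on which every nonconstant rational affine function tends to infinity in
absolute value. Along this sequence the linear inequalities do not
obstruct bounded perturbations, which restores a local form of the
S-lemma at the limit direction $v$. If $Bv=0$, or if the multiplier is
rational, we construct an integer solution from the correction
$y+\alpha(y)v$ or from a Pell equation. If the multiplier is irrational,
we use integral symmetries of the quadric. Such symmetries are also basic
to \cite{GS81,GS04}, and we call the algorithm of \cite{GS04} as a
subroutine.

The contributions of the paper are as follows.
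\begin{itemize}
\item Theorem \ref{main} is reduced to an existence statement, Theorem
\ref{exist}. (Sect. 2)
\item When $Bv=0$, Theorem \ref{exist} is proved by rounding real
solutions. (Sect. 3)
\item When $Bv\ne0$, Lemma \ref{slem} gives an S-lemma at infinity which
is valid in the presence of $P$, and Theorem \ref{exist} follows from it.
(Sect. 4)
\item As applications, we decide (I$_4$), the integer generalized trust
region subproblem, and a class of cubic and quartic inequalities over
polyhedra. We also show that continuous variables bring in a problem of
Diophantine approximation. (Sect. 5)
\end{itemize}

Throughout, for a symmetric matrix $F$ we write $F(y,z)=y^TFz$ and
$F(y)=F(y,y)$, and $F|_V$ is the restriction of this form to a subspace
$V$. A vector $y$ is \emph{null} if $B(y)=0$. A subspace is
\emph{rational} if it has a rational basis. The form $B|_V$ is
\emph{irreducible} if it is not a product of two rational linear forms on
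$V$. The Euclidean norm is $|\cdot|$, and $|\varphi|_V$ is the norm of a
linear functional restricted to $V$. The linear part of an affine map
$\gamma$ is $\bar\gamma$. Finally, $R=\{x:r_i^Tx\ge0,\ i=1,\ldots,m\}$ is
the recession cone of $P$.

\section{Reduction to a generic sequence of real solutions}

We use three known results. The first is the following.

\begin{thm}[\cite{GS04}]\label{gs}
It is decidable whether a quadratic equation with integer coefficients
has an integer solution in a given rational polyhedron.
\end{thm}

The second is Tarski's decision procedure for the first-order theory of
the reals \cite{Tar}. The third is Hoffman's bound \cite{Hof}: for a
fixed matrix $F$, every $x\in R$ lies within distance $O(|Fx|)$ of
$R\cap\ker F$.

Let
\[
\Sigma=\{x\in P:\ h(x)=0,\ f(x)\le0\},\qquad
X=\{x\in P\cap\Z^n:\ h(x)=0\}.
\]
By a \emph{solution} we mean an integer point of $\Sigma$. Call a set
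\emph{excluded} if it is of one of three types:
\begin{itemize}
\item[(E1)] a slab $\{x:|g(x)|\le M\}$ containing no solution, where $g$
is a nonconstant affine function with integer coefficients and $M$ is a
positive integer;
\item[(E2)] a rational polyhedron disjoint from $X$;
\item[(E3)] a set $D_\gamma=\{x\in\Sigma:\gamma x\in\Sigma,\
|\gamma x|<|x|\}$, where $\gamma$ is an affine map with integer
coefficients.
\end{itemize}
A solution of least norm lies in no excluded set. Call a sequence $(x_k)$
in $\Sigma$ \emph{generic} if
\begin{itemize}
\item[(G1)] $|g(x_k)|\to\infty$ for every nonconstant rational affine
function $g$;
\item[(G2)] every rational polyhedron containing infinitely many $x_k$
meets $X$;
\item[(G3)] every $D_\gamma$ contains only finitely many $x_k$.
\end{itemize}
Subsequences of generic sequences are generic.

\begin{thm}\label{exist}
Let $n\ge1$. If $\Sigma$ contains a generic sequence, then {\rm(I$_3$)}
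has a solution.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{exist}]
The algorithm is recursive in $n$, the case $n=0$ being trivial. The
integer points of a slab lie on finitely many rational hyperplanes. On
each of these they form either the empty set or a computable affine image
of $\Z^{n-1}$. Hence (E1) can be tested by recursion. Condition (E2) can
be tested by Theorem \ref{gs}, and (E3) needs no test. Whether finitely
many excluded sets cover $\Sigma$ can be tested by Tarski's procedure.

We search in parallel for a solution and for a finite cover of $\Sigma$
by excluded sets. If a cover exists, there is no solution of least norm,
and hence no solution. Conversely, suppose there is no solution. Then
every slab is excluded. Enumerate the countably many excluded sets. If no
finite number of them covers $\Sigma$, choose $x_k\in\Sigma$ outside the
first $k$. This sequence is generic, contrary to Theorem \ref{exist}. So
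one of the two searches terminates.
\end{proof}

Theorem \ref{exist} is proved by contradiction. \emph{Until the end of
Sect. 4 we fix a generic sequence and suppose that there is no solution.}
We drop the index $k$ and write $x$ for $x_k$. The symbols $O$ and $o$
refer to $k\to\infty$, statements about $x$ are meant for large $k$, and
we pass to subsequences without comment. Thus we may assume that
\[
s:=|x|\to\infty,\qquad x/s\to v.
\]
Let $W$ be the smallest rational subspace containing $v$, and put
\[
I=\{i:r_i^Tv>0\},\qquad
W^+=\{w\in W:\ r_i^Tw>0\ \text{for all } i\in I\}.
\]
The set $W^+$ is an open cone in $W$ which contains $v$.

\begin{lem}\label{basic}
The following statements hold.
\begin{itemize}
\item[\rm(i)] $B(x)=O(s)$ and $A(x)\le O(s)$. Hence $B(v)=0$ and
$A(v)\le0$.
\item[\rm(ii)] A rational linear map vanishing at $v$ vanishes on $W$. If
$F$ is a rational symmetric matrix and $F(v,\cdot)$ vanishes on $W$, then
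$F|_W=0$.
\item[\rm(iii)] $r_i^Tx\to+\infty$ for all $i$, and $r_i$ vanishes on $W$
for $i\notin I$. Hence $x+\delta+w\in P\cap\inte R$ whenever $\delta$ is
bounded, $w\in W$ and $w=o(s)$.
\item[\rm(iv)] A real affine function whose linear part is positive at
$v$ is positive at some point of $X$.
\item[\rm(v)] If $A|_W\ne0$, then $A$ is negative at points of $W$
arbitrarily close to $v$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from $h(x)=0$ and $f(x)\le0$. For (ii), the kernel of
the map and the radical of $F|_W$ are rational subspaces containing $v$.
Part (iii) follows from (G1) and (ii). For (iv), take a narrow rational
polyhedral cone with $v$ in its interior and truncate it far from the
origin. The function is positive on the resulting polyhedron, which
contains $x$, so (G2) applies. If (v) fails, then $A(v)=0$ and $v$ is a
local minimizer of $A|_W$. So $A(v,\cdot)$ vanishes on $W$, and $A|_W=0$
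by (ii).
\end{proof}

The proof now divides according to the following condition.

\begin{ass}\label{as}
$Bv\ne0$.
\end{ass}

\section{Integer solutions when Assumption \ref{as} fails}

\begin{prop}\label{p1}
Theorem \ref{exist} holds when $Bv=0$.
\end{prop}

\begin{proof}
By Lemma \ref{basic}(ii), $BW=0$. We treat $b^Tv=0$ in Case (a) and
$b^Tv\ne0$ in Case (b).

\medskip\noindent
(a) Suppose $b^Tv=0$. Then $h$ is invariant under translation by $W$, and
we argue with rays as in \cite{DDM}. If $x^0\in X$ and $w\in W^+$ is an
integer vector, then $x^0+tw\in X$ for $t=0,1,2,\ldots$, and
\[
f(x^0+tw)=f(x^0)+2t\,(Ax^0+a)^Tw+t^2A(w).
\]
If $A|_W\ne0$, Lemma \ref{basic}(v) gives such a $w$ with $A(w)<0$. Since
$X\ne\emptyset$ by (G2), we obtain a solution.

If $A|_W=0$, choose an integer $w\in W^+$ with $v^Tw>0$. Then $x-w\in P$,
$h(x-w)=0$ and $|x-w|<|x|$. By (G3), $f(x-w)>0\ge f(x)$, and so
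$(Ax+a)^Tw<0$. By (G1) and (G2), the same inequality holds at some
$x^0\in X$. Then $x^0+tw$ is a solution for large $t$.

\medskip\noindent
(b) Suppose $b^Tv\ne0$. Write $x=w+y$ with $w\in W$ and $y\perp W$, so
that $w/s\to v$ and $y=o(s)$. Fix $x^0\in X$ and an integer $w_0\in W$
with $b^Tw_0\ne0$, and put $N=2|b^Tw_0|$.

We first describe a rounding procedure. Fix $\theta>0$. Let $w'\in W$
satisfy $b^Tw'=\theta^2b^Tw$, and let $w'/s$ converge to a point of
$W^+$. Take any $z\in x^0+N\Z^n$ at bounded distance from $w'+\theta y$.
Since $BW=0$,
\[
h(z)=\theta^2h(x)+O(|y|+1)=o(s).
\]
Moreover $N$ divides $h(z)$. Therefore
\begin{equation}\label{round}
\hat z=z-\frac{h(z)}{2b^Tw_0}\,w_0
\end{equation}
is an integer point with $h(\hat z)=0$. It differs from $w'+\theta y$ by
a bounded vector plus a vector of $W$ of size $o(s)$. For $i\notin I$ we
have $r_i^T\hat z=\theta r_i^Tx+O(1)\to\infty$, and for $i\in I$ the
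quotient $r_i^T\hat z/s$ has a positive limit. Hence $\hat z\in X$. It
remains to choose $\theta$, $w'$ and $z$ so that $f(\hat z)\le0$.

\smallskip\noindent
(b-1) Suppose $A|_W\ne0$. Choose $w^-\in W^+$ close to $v$ with
$A(w^-)<0$. Take $\theta=1$ and $w'=(b^Tw/b^Tw^-)\,w^-$. Then
$f(\hat z)/s^2$ has a negative limit.

\smallskip\noindent
(b-2) Suppose $A|_W=0$ and $AW\ne0$. By (G1),
$G:=|A(y,\cdot)|_W=|A(x,\cdot)|_W\to\infty$. Let $\varphi\ne0$ be the
limit of $A(y,\cdot)/G$ on $W$. Take $w'=\theta^2w+sw_1$, where
$w_1\in W$ is a small fixed vector with $b^Tw_1=0$. From $f(x)\le0$ we
get $A(y)\le-2A(w,y)+O(s)$, whence
\[
f(\hat z)=2\theta A(w',y)+\theta^2A(y)+o(sG)
\le2\theta sG\left[(\theta^2-\theta)\varphi(v)+\varphi(w_1)+o(1)\right].
\]
If $\varphi(v)\ne0$, the bracket is negative for $w_1=0$ and one of
$\theta=\frac12$, $\theta=2$. If $\varphi(v)=0$, then $\varphi$ is not a
multiple of $b^T$ on $W$. We then take $\theta=1$ and $\varphi(w_1)<0$.

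\smallskip\noindent
(b-3) Suppose $AW=0$. If there is a $w_1\in W$ with $b^Tw_1=0$ and
$a^Tw_1<0$, scale it to be small and take $\theta=1$, $w'=w+sw_1$. Then
$f(\hat z)=f(x)+2s\,a^Tw_1+o(s)<0$.

Otherwise there is a rational $\mu$ such that $p=f+\mu h$ is invariant
under $W$. Take $\theta=1$ and $w'=w$, and note that $p(x)\le0$. We can
choose $z$ with $p(z)\le0$. This is clear if $p$ is constant. If it is
not, choose $z$ at bounded distance from $x$ with
$\nabla p(x)^T(z-x)\le-|\nabla p(x)|$. For affine $p$ this suffices. For
nonaffine $p$, (G1) gives $|\nabla p(x)|\to\infty$, and
$p(z)\le p(x)-|\nabla p(x)|+O(1)<0$. Finally,
$f(\hat z)=p(\hat z)=p(z)\le0$.
\end{proof}

\section{Integer solutions when Assumption \ref{as} holds}

In this section $Bv\ne0$. We need a supply of integer points of the
quadric in prescribed directions. The next lemma obtains them from the
Pell equation, and is proved in the Appendix.

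\begin{lem}\label{pell}
Let $V$ be a rational subspace containing $v$, such that $B|_V$ is
irreducible and $B(v,\cdot)$ does not vanish on $V$. Let $\Omega$ be an
open subset of $V$ containing null vectors arbitrarily close to $v$. Then
there are $x^0\in X$, $v_+\in\Omega$ and integer points $z_j\in x^0+V$
such that
\[
h(z_j)=0,\qquad z_j=t_jv_++O(1),\qquad t_j\to+\infty\quad(j\to\infty).
\]
\end{lem}

The following lemma takes the place of the S-lemma with equality. Recall
that we are supposing (I$_3$) to have no solution.

\begin{lem}\label{slem}
\begin{itemize}
\item[\rm(i)] There is no sequence $x'\in\inte R$ with $x'/|x'|\to v$,
$B(x')=0$ and $A(x')<0$.
\item[\rm(ii)] There is a $\mu\in\R$ with $(A+\mu B)v=0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We first check that $B$ is irreducible. Suppose $B=g_1g_2$ with
rational linear forms. As $B(v)=0$, we may assume $g_2(v)=0$. As
$Bv\ne0$, we have $g_1(v)\ne0$ and $g_2\ne0$. Then $|B(x)|/s\to\infty$ by
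(G1), contradicting Lemma \ref{basic}(i).

If a sequence $x'$ exists, apply Lemma \ref{pell} with $V=\R^n$ and
$\Omega=\{y\in\inte R:A(y)<0\}$. For large $j$, $z_j\in P$ and
$f(z_j)<0$, so $z_j$ is a solution.

(ii) Otherwise $Av$ and $Bv$ are linearly independent. Choose
$\delta_1,\delta_2$ with
\[
A(v,\delta_1)=-1,\quad B(v,\delta_1)=0,\quad
A(v,\delta_2)=0,\quad B(v,\delta_2)=1.
\]
For fixed $M$ and bounded $\tau$, the point
$x'=x+M\delta_1+\tau\delta_2\in\inte R$ satisfies
\[
B(x')=B(x)+2\tau s+o(s),\qquad A(x')=A(x)-2Ms+o(s).
\]
By Lemma \ref{basic}(i) and the intermediate value theorem, $B(x')=0$ for
a bounded $\tau$, and $A(x')<0$ if $M$ is large. This contradicts (i).
\end{proof}

With this $\mu$, define
\[
p=f+\mu h,\qquad C=A+\mu B,\qquad \lambda(y)=2(a+\mu b)^Ty.
\]
We have $f=p$ where $h=0$, and $A=C$ on null vectors. Moreover,
\begin{equation}\label{pfacts}
Cx=o(s),\qquad C(x)+\lambda(x)\le O(1),\qquad
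p(y+w)=p(y)+\lambda(w)\ \text{ if } Cw=0.
\end{equation}
Let $\ell(y)$ be the functional $w\mapsto(By+b)^Tw$ on $W$, and put
$L=|\ell(x)|_W$. Since $BW\ne0$, (G1) gives $L\to\infty$. If $B|_W\ne0$,
then $L$ has exact order $s$ by Lemma \ref{basic}(ii).

We shall repeatedly return a perturbed point $x'=x+o(s)$ to the null cone
by one of two rules.
\begin{itemize}
\item[(R1)] If $B(x')=O(s)$, there is a bounded $\delta$ with
$B(x'+\delta)=0$, and $C(x'+\delta)=C(x')+o(s)$.
\item[(R2)] If $B(x')=o(sL)$, and a fixed $w_0\in W$ satisfies
$L=O(|B(x',w_0)|)$, there is a $\tau=o(s)$ with $B(x'+\tau w_0)=0$.
\end{itemize}
For (R1), move along a fixed vector not orthogonal to $Bv$ and use
$Cx'=o(s)$. For (R2), the equation for $\tau$ is linear if $B(w_0)=0$. If
$B(w_0)\ne0$, then $L$ has order $s$, and the smaller root is $o(s)$.

\begin{prop}\label{p2}
Theorem \ref{exist} holds when $Bv\ne0$ and $\mu$ is rational.
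\end{prop}

\begin{proof}
We first show that $p(x)\le0$ is due to the linear term of $p$. We then
construct a solution in Cases (c-1) and (c-2).

Here $CW=0$. If $C=0$, then $\{p\le0\}$ is a rational polyhedron and (G2)
gives a solution. So assume $C\ne0$. By (G1), $u:=|Cx|\to\infty$.

Let $\delta$ be bounded. Then $B(x+\delta)=O(s)=o(sL)$, and (R2) moves
$x+\delta$ to a null vector in $\inte R$ without changing the value of
$C$. Lemma \ref{slem}(i) gives $C(x+\delta)\ge0$. Taking
$\delta=-MCx/u$ yields $C(x)\ge2Mu-O(1)$ for every fixed $M$. With
$S:=-\lambda(x)$, we conclude from (\ref{pfacts}) that
\begin{equation}\label{scales}
0\le C(x)\le S+O(1),\qquad u=o(S),\qquad S=O(s).
\end{equation}
If $\lambda$ does not vanish on $W$, then $\lambda(v)\ne0$ and $S$ has
order $s$. In either event there is a constant $c_1$ such that
\begin{equation}\label{lamW}
|\lambda(w)|\le c_1\,|w|\,S/s\qquad\text{for all } w\in W.
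\end{equation}

\medskip\noindent
(c-1) Suppose $u=o(L)$. Let $Q=R\cap\ker C$ and $V=\spn Q$. The subspace
$V$ is rational and contains $v$, hence $W$. By Hoffman's bound there is
a point of $Q$ within $O(u)$ of $x$. Adding a fixed point of $\relint Q$,
we obtain $\kappa\in\relint Q$ with $|\kappa-x|=O(u)$. Then
\[
B(\kappa)=O(su)=o(sL),\qquad |B(\kappa,\cdot)|_W=L+o(L).
\]
By (R2) there is a null vector $\kappa'=\kappa+w$ with $w\in W$ and
$w=o(s)$. It lies in $\relint Q$, because $r_i^T\kappa'>0$ for $i\in I$
and $r_i^T\kappa'=r_i^T\kappa$ for $i\notin I$. By (\ref{scales}) and
(\ref{lamW}), $\lambda(\kappa')=-S+o(S)<0$. Also
$|B(\kappa',\cdot)|_W=L+o(L)\ne0$, since $B(w,\cdot)$ on $W$ is either
zero or $o(s)=o(L)$.

Thus $W$ is not contained in the radical of $B|_V$. The radical is
rational, so $B(v,\cdot)$ does not vanish on $V$. Furthermore, $B|_V$ is
irreducible. Indeed, if $B|_V=g_1g_2$ with, say, $g_2(\kappa')=0$, then
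$B(\kappa',\cdot)=\frac12g_1(\kappa')g_2$ on $V$. So $g_2$ does not
vanish on $W$, and $g_2(v)\ne0$. As $\kappa'/s\to v$, this contradicts
$g_2(\kappa')=0$.

Apply Lemma \ref{pell} with $\Omega=\{y\in\relint Q:\lambda(y)<0\}$. Each
$r_i$ either vanishes on $V$ or is positive at $v_+$, so $z_j\in P$ for
large $j$. Since $f(z_j)=p(x^0)+\lambda(z_j-x^0)\to-\infty$, we obtain a
solution.

\medskip\noindent
(c-2) Suppose $L=O(u)$. Then $L=o(s)$ by (\ref{scales}), so $B|_W=0$. We
scale $x$ down until $\ell(x)$ matches its value at a fixed integer
point, and then round.

Fix a small $\varepsilon>0$. We may assume that $\ell(x)/L$ converges.
Apply (G2) to the preimage under $\ell$ of a narrow truncated rational
cone around the limit. This gives a fixed $x^0\in X$ such that
$\ell_0:=\ell(x^0)\ne0$ and
\begin{equation}\label{match}
|\ell_0-\theta\ell(x)|_W\le\varepsilon|\ell_0|_W,\qquad
\text{where } \theta:=|\ell_0|_W/L.
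\end{equation}
Note that $\theta\to0$ and $\theta s\to\infty$. From an integer basis of
$W$ fixed in advance, choose $w_0$ with
$|\ell_0(w_0)|\ge c_0|\ell_0|_W$, where $c_0>0$ depends only on the
basis. Put $N=2|\ell_0(w_0)|$.

Let $Q=\{y\in R: B(y,w)=0\text{ for all }w\in W\}$. By Hoffman's bound
there is an $x'\in Q$ with $|x'-x|=O(L)$. Since $x=sv+o(s)$ and
$B(v,x')=0$,
\[
B(x')=B(x)+2B(x,x'-x)+O(L^2)=-2s\,\ell(x)(v)+o(sL).
\]
Write $\theta x'$ as a nonnegative combination of integer generators of
$Q$, and round the coefficients down to multiples of $N$. This gives
$z\in Q\cap N\Z^n$ with $z=\theta x'+O(1)$. As $B(v,\cdot)$ vanishes on
$\spn Q$, we have $B(x',z-\theta x')=o(s)$, and so
$B(z)=\theta^2B(x')+o(\theta s)$. Consequently,
\[
h(x^0+z)=2(Bx^0+b)^Tz+B(z)
=2\theta s\,\big(\ell_0-\theta\ell(x)\big)(v)+o(\theta s).
\]
This integer is divisible by $N$. Define
\[
\alpha=-\frac{h(x^0+z)}{2\ell_0(w_0)}\in\Z,\qquad
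\hat z=x^0+z+\alpha w_0.
\]
Since $B(z,w_0)=B(w_0)=0$, we have $h(\hat z)=0$. By (\ref{match}),
$|\alpha w_0|\le c_2\varepsilon\theta s$ for large $k$, where $c_2$ does
not depend on $\varepsilon$ or $x^0$. For $i\notin I$, we have
$r_i^T\hat z\ge r_i^Tx^0\ge\beta_i$. For $i\in I$,
\[
r_i^T\hat z\ge\theta s\,\big(r_i^Tv-c_2\varepsilon|r_i|+o(1)\big).
\]
Hence $\hat z\in X$ if $\varepsilon$ is small.

It remains to estimate $f(\hat z)$. We have $|Cx'|=O(u)$,
$C(x')=O(S+Lu)$ and $\lambda(x')=-S+O(L)$. Therefore
\[
p(x^0+z)=\theta^2C(x')+\theta\lambda(x')+O(\theta u+1)
=-\theta S+o(\theta S).
\]
Here we used $\theta^2(S+Lu)=\theta\,O(S/L+u)$, $1=O(\theta L)$,
$L=O(u)$ and $u=o(S)$. By (\ref{lamW}),
\[
f(\hat z)=p(x^0+z)+\lambda(\alpha w_0)
\le-\theta S\,\big(1-c_1c_2\varepsilon+o(1)\big)<0
\]
for small $\varepsilon$. Thus $\hat z$ is a solution.
\end{proof}

The last case is the one illustrated by Example \ref{ex2}.

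\begin{prop}\label{p3}
Theorem \ref{exist} holds when $Bv\ne0$ and $\mu$ is irrational.
\end{prop}

\begin{proof}
The proof has four steps. Steps 1 and 2 show that $B|_W\ne0$ and that
$C|_W$ is positive semidefinite. Step 3 derives integral symmetries of
the quadric from this. Step 4 uses them to find a solution or to
contradict (G3).

\medskip\noindent
{\bf Step 1.} Let $\sigma$ range over the field automorphisms of
$\mathbb C$. The vectors $\sigma(v)$ span a subspace of
$W\otimes\mathbb C$ which is stable under every $\sigma$. That subspace
is defined over $\Q$ and contains $v$, so it is all of
$W\otimes\mathbb C$. The $\sigma(v)$ with $\sigma(\mu)=\mu$ span a
subspace stable under complex conjugation. We write it as
$K\otimes\mathbb C$, with $K\subseteq W$ real. Then
\begin{equation}\label{K}
v\in K,\qquad CK=0,\qquad\text{and}\qquad
\lambda(v)=0\ \Longrightarrow\ \lambda|_K=0.
\end{equation}
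The remaining conjugates satisfy
$C\sigma(v)=(\mu-\sigma(\mu))B\sigma(v)$ with a nonzero factor. Finitely
many of them, together with $K$, span $W\otimes\mathbb C$. Hence there is
a constant $c_3$ such that
\begin{equation}\label{galois}
|B(y,\cdot)|_W\le c_3\big(|B(y,\cdot)|_K+|C(y,\cdot)|_W\big)
\qquad\text{for all } y\in\R^n.
\end{equation}

We claim that $B|_W\ne0$. Suppose instead that $B|_W=0$. Then
$A(v,\cdot)=-\mu B(v,\cdot)$ vanishes on $W$, so $A|_W=C|_W=0$. Fix $M>0$
with $C(x)\le Ms$, and put $G=|C(x,\cdot)|_W$.

If $L=O(G)$, choose a fixed $w\in W$ with $L=O(|C(x,w)|)$. Let
$x'=x+\tau w$, where $\tau=-Ms/C(x,w)=O(s/L)$. Then $C(x')\le-Ms$ and
$B(x')=O(s)$. Rule (R1) now contradicts Lemma \ref{slem}(i).

If $G=o(L)$, then (\ref{galois}) gives a fixed $w_0\in K$ with
$L=O(|B(x,w_0)|)$. We have $CW\ne0$, because $W$ contains a rational
vector not annihilated by $B$, and $\mu$ is irrational. Choose $w\in W$
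and $\delta$ with $C(w,\delta)=1$. Let $\omega\to\infty$ so slowly that
\[
\omega=o(L),\qquad \omega=o(r_i^Tx)\ \text{ for all } i,\qquad
\omega|Cx|+\omega^2=o(s).
\]
For one choice of sign, $x'=x\pm\omega\delta$ satisfies
$|C(x',w)|\ge\omega$. Let $x''=x'+\tau w$, where
$\tau=-Ms/C(x',w)=O(s/\omega)$. Then
\[
C(x'')\le-Ms+o(s),\qquad B(x'')=O(\omega s+|\tau|L)=o(sL),\qquad
B(x'',w_0)=B(x,w_0)+O(\omega).
\]
Rule (R2) along $w_0$ produces a null vector in $\inte R$ with the same
negative value of $C$. This again contradicts Lemma \ref{slem}(i), and
the claim is proved.

\medskip\noindent
{\bf Step 2.} By Lemma \ref{basic}(ii), $B(v,\cdot)$ does not vanish on
$W$. By (\ref{galois}) with $y=v$, it does not vanish on $K$. Choose
$v'\in K$ with $B(v,v')=1$. After subtracting a multiple of $v$, we may
assume $B(v')=0$.

Suppose $C(w)<0$ for some $w\in W$. Take $\tau=\pm s^{2/3}$ with
$\tau C(x,w)\le0$. Then
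\[
C(x+\tau w)\le O(s)+s^{4/3}C(w)<0,\qquad B(x+\tau w)=O(s^{5/3})=o(sL).
\]
Rule (R2) along $v'$ contradicts Lemma \ref{slem}(i). Thus $C|_W$ is
positive semidefinite.

We also have $\lambda(v)\le0$. Otherwise (\ref{pfacts}) gives
$C(x)\le-\lambda(v)s+o(s)$, and (R1) contradicts Lemma \ref{slem}(i).

\medskip\noindent
{\bf Step 3.} Put $\pi_+(y)=(By+b)^Tv'$ and $\pi_-(y)=(By+b)^Tv$. For
$t>0$, define
\[
g_t(y)=y+(t^{-1}-1)\,\pi_+(y)\,v+(t-1)\,\pi_-(y)\,v'.
\]
Direct expansion shows that $h\circ g_t=h$, $g_t^{-1}=g_{1/t}$,
$\bar g_tv=v/t$ and $\bar g_tv'=tv'$. The linear part $\bar g_t$ has
determinant one. It preserves $B$, and it preserves $C$ because $CK=0$.
Hence it preserves $A$. If $\lambda(v)=0$, then $g_t$ also preserves $p$
and $f$, by (\ref{pfacts}) and (\ref{K}).

We now use the standard compactness argument for anisotropic forms
\cite{MT}. Let $\Lambda=W\cap\Z^n$ and $0\ne z\in\Lambda$. If $A(z)$ or
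$B(z)$ is nonzero, it is a nonzero integer preserved by $\bar g_t$. Then
$|\bar g_tz|$ is bounded below independently of $z$ and $t$. If
$A(z)=B(z)=0$, then $C(z)=0$, so $C(z,\cdot)$ vanishes on $W$ by Step 2.
As $\mu$ is irrational, $B(z,\cdot)$ vanishes on $W$, and $\bar g_tz=z$.

The lattices $\bar g_t\Lambda$ in $W$ therefore have constant covolume
and no short vectors. By Mahler's criterion \cite[Ch.~V]{Cas}, they have
bases of bounded length. Extend a basis $e_1,\ldots,e_l$ of $\Lambda$ to
a basis $e_1,\ldots,e_n$ of $\Z^n$. Define an affine bijection $\rho_t$
of $\Z^n$ as follows.
\begin{itemize}
\item The vectors $\bar\rho_te_1,\ldots,\bar\rho_te_l$ form a basis of
$\Lambda$ whose image under $\bar g_t$ is bounded.
\item For $j>l$, choose $\bar\rho_te_j\in e_j+\Lambda$ with bounded image
under $\bar g_t$.
\item Choose $\rho_t(0)\in\Lambda$ with bounded image under $g_t$.
\end{itemize}
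The last two choices are possible because $g_ty-y\in W$ for all $y$, and
$W$ lies within bounded distance of $\bar g_t\Lambda$.

The affine maps $\psi_t=g_t\rho_t$ are bounded and have determinant
$\pm1$. So $h\circ\rho_t=h\circ\psi_t$ has bounded integer coefficients.
The same holds for $f\circ\rho_t$ if $\lambda(v)=0$. Choose a sequence
$T$ of parameters tending to infinity, along which these polynomials are
constant and $\psi_t$ converges to an invertible map $\psi$. For
$t,t'\in T$, the map
\begin{equation}\label{gamma}
\gamma=\rho_{t'}\rho_t^{-1}=g_{t'}^{-1}\,\psi_{t'}\psi_t^{-1}\,g_t
\end{equation}
preserves $\Z^n$ and $h$, and preserves $f$ if $\lambda(v)=0$. It also
satisfies $\gamma y-y\in W$ for all $y$. In particular, it does not
change $r_i^Ty$ for $i\notin I$.

\medskip\noindent
{\bf Step 4.} Suppose $\lambda(v)=0$. Let $t'\to\infty$ in $T$, with
$t>2t'$. Then $\psi_{t'}\psi_t^{-1}$ tends to the identity, and
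$\|\bar g_{t'}^{-1}\|=O(t')$. By (\ref{gamma}),
\[
\bar\gamma v=\frac{t'}{t}\,(v+\eta),\qquad \eta\in W,\quad \eta\to0.
\]
Fix $t$ and $t'$ so that $\bar\gamma v\in W^+$ and $|\bar\gamma v|<1$.
Since $\gamma x=s\bar\gamma v+o(s)$, we get $\gamma x\in\Sigma$ and
$|\gamma x|<|x|$ for all large $k$. This contradicts (G3).

Suppose $\lambda(v)<0$. Fix $t\in T$ so large that
$B(\bar\psi\bar\psi_t^{-1}v,v')>0$. The linear part of the affine
function $y\mapsto\pi_+(\psi\psi_t^{-1}g_ty)$ is then positive at $v$. By
Lemma \ref{basic}(iv), this function has a value $\nu>0$ at some
$x^0\in X$. Now let $t'\to\infty$ in $T$. The points
$y_{t'}=\psi_{t'}\psi_t^{-1}g_tx^0$ converge, and $\pi_+(y_{t'})\to\nu$.
By (\ref{gamma}),
\[
\gamma x^0=y_{t'}+(t'-1)\,\pi_+(y_{t'})\,v+(1/t'-1)\,\pi_-(y_{t'})\,v'.
\]
Hence $\gamma x^0\in X$ for large $t'$. By (\ref{pfacts}),
\[
f(\gamma x^0)=p(\gamma x^0)
=(t'-1)\,\pi_+(y_{t'})\,\lambda(v)+O(1)\to-\infty,
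\]
and we obtain a solution.
\end{proof}

Propositions \ref{p1}, \ref{p2} and \ref{p3} together prove Theorem
\ref{exist}, and with it Theorem \ref{main}.

\section{Application to integer (GTRS) and related problems}

Introducing the value $z=h(x)$ as a new integer variable gives a flexible
form of Theorem \ref{main}.

\begin{cor}\label{c1}
Given a quadratic function $h$ on $\R^n$ and a quadratic function $q$ on
$\R^{n+1}$, both with integer coefficients, and a rational polyhedron
$P'\subseteq\R^{n+1}$, it is decidable whether some $x\in\Z^n$ satisfies
\[
(x,h(x))\in P',\qquad q(x,h(x))\le0.
\]
In particular, {\rm(I$_4$)} is decidable.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the system $(x,z)\in P'$, $h(x)-z=0$,
$q(x,z)\le0$. For (I$_4$), take $P'=P\times(-\infty,0]$ and $q=f$.
\end{proof}

The corollary also decides, over the integer points of a polyhedron,
every cubic inequality $g(x)h(x)+f(x)\le0$ with $g$ affine, and every
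quartic inequality $h(x)^2+f(x)\le0$. The latter includes the double well
potentials mentioned in \cite{XWS}.

Next, consider the integer generalized trust region subproblem
\[
({\rm IGTRS})\qquad
\inf\{f(x):\ l_1\le h(x)\le l_2,\ x\in P\cap\Z^n\},
\]
where $l_1\in\Z\cup\{-\infty\}$ and $l_2\in\Z\cup\{+\infty\}$.

\begin{cor}
Given an integer $t$, it is decidable whether the optimal value of
{\rm(IGTRS)} is at most $t$. If the optimal value is finite, it can be
computed together with a minimizer.
\end{cor}

\begin{proof}
Since $f$ takes integer values, the first statement is Corollary \ref{c1}
with $P'=P\times[l_1,l_2]$ and $q=f-t$. For the second, find a feasible
point by enumeration. Starting from its objective value, lower $t$ until
the answer becomes negative. A minimizer is then found by enumeration.
\end{proof}

The theorem of \cite{DDM} for one constraint allows continuous variables.
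With two constraints, they raise a difficulty of a different kind.

\begin{prop}
An algorithm for the mixed-integer version of {\rm(I$_4$)} would compute,
to any prescribed accuracy, the number
\[
\zeta=\inf\{\sqrt2\,x_2^2-x_1^2:\ x_1,x_2\in\Z,\ x_2\ge1,\
x_1^2\le\sqrt2\,x_2^2\}.
\]
\end{prop}

\begin{proof}
With $q_1,q_2$ as in Example \ref{ex2}, put $F=q_1+x_3^2+2y_3^2$ and
$H=q_2+2x_3y_3$. Then
\[
F-\sqrt2H=(x_1-\sqrt2y_1)^2+\sqrt2\,(x_2-\sqrt2y_2)^2+(x_3-\sqrt2y_3)^2.
\]
Thus $F\le0\le H$ holds if and only if $x_j=\sqrt2y_j$ for $j=1,2,3$ and
$F=H=0$. Given the first condition, the second says that
$x_1^2+x_3^2=\sqrt2x_2^2$. Let $x_1,x_2$ be integer variables, let the
others be continuous, and impose $x_2\ge1$ and $|x_3|\le\delta$ for a
rational $\delta>0$. The system is feasible if $\zeta<\delta^2$ and
infeasible if $\zeta>\delta^2$. Bisection on $\delta$ completes the
proof.
\end{proof}

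The number $\zeta$ measures how well $2^{1/4}$ is approximated from below
by rationals. If $\zeta=0$, then $2^{1/4}$ has unbounded partial
quotients. We know of no method for computing $\zeta$.

\section{Concluding remarks}

We have shown that pure integer programming remains decidable when a
second quadratic constraint is added, and that one of the two constraints
may be an equation. The S-lemma with equality fails on a polyhedron.
However, once the rational slabs have been handled by induction, the
multiplier is needed only at a single direction at infinity, and there it
exists for every infeasible instance.

The result has three limitations. The algorithm finds its certificates by
enumeration, and we have no bound on its running time. It decides each
threshold for (IGTRS), but we have not shown how to recognize that the
optimal value is $-\infty$. It also does not cover continuous variables,
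where one meets the obstacle described in Sect. 5. It would be
interesting to know whether (I$_3$) is in NP, with solutions represented
in some compressed form.

\section*{Appendix}

We prove Lemma \ref{pell}. Choose a null vector $v'\in V$ with
$B(v,v')=1$, and a null vector $\tilde v\in\Omega$ so close to $v$ that
$B(\tilde v,v')>0$. Take a rational $\xi\in V$ near $\tilde v$ with
$B(\xi)\ne0$, and consider the quadratic form
\[
\Delta(y)=B(\xi,y)^2-B(\xi)B(y),\qquad y\in V.
\]
It is not the square of a rational linear form, since $B|_V$ is
irreducible. It therefore takes a nonsquare value at some rational $y_0$.
Indeed, after diagonalization, either some coefficient is not a square,
or two coefficients are nonzero squares and $\Delta$ represents $2$.
Choose a prime $q$ such that $\Delta(y_0)$ is not a square in $\Q_q$.
Nonsquares form an open subset of $\Q_q$. By weak approximation, the
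rational $y$ for which $\Delta(y)$ is not a square are dense in $V$.

Choose such a $y$ near $v'$, and let $\Pi=\spn\{\xi,y\}$. The form $B$
has two distinct null lines in $\spn\{\tilde v,v'\}$. If the
approximations are close enough, $\Pi$ therefore contains null vectors
$v_+$ near $\tilde v$ and $v_-$ near $v'$, with
\[
v_+\in\Omega,\qquad B(v_+,v_-)>0,\qquad B(v,v_-)>0.
\]
The binary form $B|_\Pi$ is indefinite and has nonsquare discriminant. By
the Pell equation, it has an isometry $E$ which preserves $\Pi\cap\Z^n$
and satisfies $Ev_\pm=\epsilon^{\pm1}v_\pm$ for some $\epsilon>1$.

By Lemma \ref{basic}(iv), there is an $x^0\in X$ with
$(Bx^0+b)^Tv_->0$. Let $y^0\in\Pi$ be the rational vector for which
$B(y^0,\cdot)$ agrees with $(Bx^0+b)^T$ on $\Pi$. Then
$y^0=\alpha_+v_++\alpha_-v_-$ with $\alpha_+>0$, and
\[
h(x^0-y^0+y')=B(y')-B(y^0)\qquad\text{for all } y'\in\Pi.
\]
The map $E$ permutes the finitely many classes modulo $\Pi\cap\Z^n$ of
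vectors with a given denominator. After replacing $E$ by a power, we may
assume that $Ey^0-y^0\in\Z^n$. The points $z_j=x^0-y^0+E^jy^0$ are then
integer points of $x^0+V$ with $h(z_j)=0$, and
$z_j=\epsilon^j\alpha_+v_++O(1)$. \qed

\end{document}
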